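# Singular solutions of the p-Stokes system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let 3/2 < p < 2. In every sufficiently large dimension we construct a weak solution of the p-Stokes system, with symmetric gradient and zero force, that is homogeneous of degree α ∈ (0,1). Its gradient is unbounded, and α can be made arbitrarily small by increasing the dimension. Thus Uhlenbeck's regularity theorem does not extend to power-law fluids. The singularity persists for the non-degenerate law and in the presence of convection.

## 1. Introduction

Slow steady flows of a power-law fluid satisfy
$$\operatorname{div}\mathbb S_\mu(\mathcal Du)-\nabla\Pi=f,\qquad \operatorname{div}u=0,\qquad \mathbb S_\mu(A)=(\mu+|A|^2)^{\frac{p-2}{2}}A, \tag{1}$$
where $\mathcal Du=\frac12(\nabla u+\nabla u^T)$ and $\mu\ge0$. The basic regularity question is whether weak solutions with smooth $f$ have bounded, or Hölder continuous, gradients.

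**Previous results.** For the $p$-Laplace system, which has the full gradient and no pressure, the answer is yes in every dimension (Uhlenbeck [18]; Acerbi–Fusco [1] for $p<2$). Crispo and Maremonti [4] kept the pressure but replaced $\mathcal Du$ by $\nabla u$. For this modified system they proved $D^2u\in L^q$, $q>n$, when $2-p$ is small in terms of $n$ and $q$. They left the true system (1) open.

For (1), the following are known:

- Hölder continuity of the gradient in the plane [10, 7];
- partial regularity in higher dimensions [8];
- the higher integrability that follows from $\nabla(|\mathcal Du|^{(p-2)/2}\mathcal Du)\in L^{2+\epsilon}_{\rm loc}$ [6];
- full regularity for small data when $\mu>0$ [3].

Everywhere regularity for $n\ge3$ is stated as an open problem by Diening, Kaplický and Schwarzacher [7]; see also [2]. Singular minimizers of general convex integrals are known [14, 17, 13], but there the integrand is built to fit the singular map. To my knowledge, no interior singularity was known for (1) with smooth $f$, for any $p$ or $n$.

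**Theorem 1.** *Let $3/2<p<2$ and $0<\alpha_0<1$. There is $n_0$ such that for every $n\ge n_0$, system (1) with $\mu=0$, $f=0$ has a weak solution $(u,\Pi)\in W^{1,p}_{\rm loc}(\mathbb R^n)\times L^{p'}_{\rm loc}(\mathbb R^n)$ with the following properties. The field $u$ is homogeneous of some degree $\alpha\in(0,\alpha_0)$, it is smooth away from the origin, and*
$$|\mathcal Du(\mathbf x)|\asymp|\mathbf x|^{\alpha-1}.$$

In particular, the minimizer of $\int_{B_1}|\mathcal Du|^p$ among divergence-free fields with given smooth boundary values need not be Lipschitz, or even $C^{0,\alpha_0}$. Its stress is not in BMO, so the planar estimates of [7] do not extend to all dimensions.

**Theorem 2.** *Let $p,n,\alpha$ be as in Theorem 1 and let $\mu\ge0$. In a small ball, (1) with $f=0$ has a weak solution with $|\mathcal Du|\asymp|\mathbf x|^{\alpha-1}$ and $u\notin C^{0,\alpha_0}$. The same holds with $f=(u\cdot\nabla)u$. If $\mu>0$, there is $f\in C_c^\infty(\mathbb R^n)$ for which (1) has a compactly supported weak solution with this singularity.*

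So the conclusion of [4] is false for the true $p$-Stokes system, for every fixed $p\in(3/2,2)$, once $n$ is large. The proof gives no explicit $n_0$. It does not decide the case $n=3$, nor the ranges $p\le 3/2$ and $p>2$.

**Method.** Axisymmetric homogeneous solutions satisfy a fourth-order ODE, which simplifies as $n\to\infty$. We must match a solution regular on the equatorial hyperplane with one regular on the axis. For small $\alpha$, both follow the same slow solution, and they are too close to compare on the real line. We continue both into the complex plane until they deviate visibly from the slow solution, and match the deviations by a topological argument.

The parabolic nature of the limit $n\to\infty$ is familiar from [16, 5]. The use of complex time and complex turning points comes from delayed bifurcation theory [15] and exponential asymptotics [11]. No result of those papers is used.

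## 2. Reduction to an ODE

Throughout,
$$b=p-1,\qquad \theta=2-p\in(0,\tfrac12),\qquad \kappa=\tfrac b2(\alpha-1),\qquad \delta=\tfrac1{n-1}.$$
Write $\mathbf x=(x,y)\in\mathbb R\times\mathbb R^{n-1}$ and $t=\delta|y|^2/2$. We seek
$$u=\big(U(x,t),\,-\delta G(x,t)\,y\big),\qquad \Pi=\Pi(x,t).$$
With $H=2tG_t$ and $B=G_x-U_t$,
$$|\mathcal Du|^2=U_x^2+\delta tB^2+\delta^2(G+H)^2+\delta(1-\delta)G^2 .$$
Put $\nu=|\mathcal Du|^{p-2}$, $\tau=\nu B/2$, $\sigma=\nu U_x-\Pi$ and $N=\nu(U_x+\delta G+\delta H)$. Then
$$\mathbb S_0(\mathcal Du)-\Pi\,{\rm Id}=\begin{pmatrix}\sigma&-\delta\tau y^T\\-\delta\tau y&(\sigma-N){\rm Id}+\delta\nu H({\rm Id}-y\otimes y/|y|^2)\end{pmatrix}.$$
So (1) with $\mu=0$, $f=0$ becomes
$$U_x=G+\delta H,\qquad \sigma_x=\tau+2\delta t\tau_t,\qquad (\sigma-N)_t=\tau_x+(1-\delta)\nu G_t. \tag{2}$$
We treat $\delta\ge0$ as a continuous parameter. We consider homogeneous solutions, meaning that $x\partial_x+2t\partial_t$ multiplies $U,G,\sigma,\tau$ by $\alpha,\ \alpha-1,\ 2\kappa,\ 2\kappa-1$ respectively.

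On the line $t=1$, with $z=x$, (2) is a first-order system for $Y=(U,G,G_z,\sigma)$. The last two equations are linear in $(\sigma_z,G_{zz})$, with an invertible triangular matrix when $\delta=0$ and $G>0$. Hence, on compact subsets of $\{G>0\}$, the system depends smoothly on small $\delta\ge0$.

The system is invariant under the scaling $(U,G,\sigma)\mapsto(cU,cG,c^b\sigma)$, $c>0$. If $U(0)=G_z(0)=0$, then $U$ is odd and $G,\sigma$ are even. For $\delta=0$ the system reads
$$U_z=G,\qquad G_z=\frac\alpha2U-\frac z2G+2G^\theta\sigma_z,\qquad \sigma_{zz}=\frac z2q_z-\kappa q, \tag{3}$$
where $S=G^b$ and $q=p'S-\sigma$.

The axis corresponds to $z=\infty$. To study it we use the line $x=1$, on which $t=z^{-2}$.

**Lemma 1.** *Let $(\alpha,\Xi_0)$ range over a compact subset of $(0,1)\times\mathbb R$. For some $t_0>0$ and all small $\delta\ge0$, there is a homogeneous solution of (2) on $x=1$, $0<t\le t_0$, with $G>0$, depending continuously on $(\alpha,\Xi_0,\delta)$.*

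*If $\delta=1/(n-1)$, then $\nabla u$ and $\Pi$ are locally Lipschitz across the half-axis $x>0$. If $\delta=0$, then as $t\to0$,*
$$U\to1,\quad G\to\alpha,\quad H\to0,\quad q\to-\Xi_0,\quad \tau-2\kappa\sigma\to0.$$

*Proof.* Let a dot denote $d/dt$. Put $A=\dot U$ and $\Xi=\sigma-N+2t\tau-G^b/b$. By homogeneity,
$$U_x=\alpha U-2tA,\qquad G=U_x-\delta H,\qquad B=(\alpha-1)G-H-A.$$
So all quantities are smooth functions of $t$, $\delta$, $X=(U,\Xi)$ and $W=(A,H)$. System (2) is equivalent to
$$\dot U=A,\qquad \dot\Xi=(2\kappa+1)\tau+\big((1-\delta)\nu-G^{p-2}\big)\frac H{2t},$$
$$2t(2t\dot A+\delta\dot H)+H=2t(\alpha-2)A,$$
$$2t\big[(\delta-2t)\dot\tau+\dot N\big]+\tau+(1-\delta)\nu H=2\kappa\sigma-2t(2\kappa-1)\tau .$$
The coefficient of $H/2t$ in the first line is $\delta$ times a smooth function. Up to $O(t+\delta)$ we have $\partial_A\tau=\partial_H\tau=-\nu/2$. Up to $O((t+\delta)^2)$ we have $\partial_AN=-2bt\nu$ and $\partial_HN=\delta\nu$.

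Multiply the third line by $-2/\nu$ and add the second. Together with the second line, this gives
$$2t(\delta+2t\mathcal M+\mathcal R)\dot W+W=F(t,\delta,X,W),\qquad \mathcal M=\begin{pmatrix}2b&-1\\1&0\end{pmatrix}.$$
Here $\mathcal R$ and $F$ are smooth, and $\mathcal R=O((t+\delta)^2)$. The second component of $F$ vanishes at $t=0$, and $F(0,0,X,W)=((\alpha-1)G-4\kappa\sigma/\nu,\,0)$ does not depend on $W$.

The eigenvalues $b\pm i\sqrt{1-b^2}$ of $\mathcal M$ have positive real part. We may therefore rewrite the equation as
$$2t(\delta+2t\mathcal M)\dot W+W=F+\mathcal E\,(F-W),$$
where $\mathcal E$ and its $(X,W)$-derivatives are $O(t+\delta)$.

For an eigenvalue $\lambda$, the function $\omega=2t(\delta+2t\lambda)$ satisfies $\operatorname{Re}(1/\omega)\ge c/|\omega|$ and $\int_0dt/|\omega|=\infty$. Hence $\omega\dot w+w=f$ has exactly one bounded solution for bounded $f$, and $|w(t)|\le C\sup_{(0,t)}|f|$.

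Let $X_0=(1,\Xi_0)$, and let $W_0=(A_0,0)$ solve $W_0=F(0,\delta,X_0,W_0)$. Consider the integral equations for $(X,W)$ in the norm
$$\sup_{t\le t_0}\frac{M|X-X_0|+|W-W_0|}{t}.$$
The equation for $X$ has Lipschitz constant $O(t_0+\delta)$. The equation for $W$ has constant $O(t_0+\delta)$ in $W$ and $O(1)$ in $X$. The image of the constant pair $(X_0,W_0)$ has bounded norm. Taking $M$ large, and then $t_0,\delta$ small, gives a contraction on a fixed ball.

The fixed points are equicontinuous away from $t=0$, so uniqueness gives continuous dependence. The stated limits are the values at $(X_0,W_0)$. If $\delta>0$, then $\dot X$ and $\dot W$ are bounded and $H=O(t)$, which gives the Lipschitz assertion. ∎

## 3. Variables for the limit equation

Until Section 7 we study (3). Put $\zeta=z^2/4$ and let a prime denote $d/d\zeta$. The quantities
$$w=\frac{\alpha U}{zG},\qquad P=-\frac{4\sigma_z}{zS},\qquad K=\frac{2\kappa q}{\zeta S}$$
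determine $Y$ up to scaling. With $D=w-1-P=G'/G$, system (3) gives
$$w'=-wD+\frac{\alpha-w}{2\zeta},\qquad P'=K-P-(bP+2p)D-\frac P{2\zeta}. \tag{4}$$

We replace $K$ by an almost conserved quantity. Let
$$\chi(z)=\frac1{\Gamma(2\kappa+1)}\int_0^\infty e^{-zs-s^2}s^{2\kappa}\,ds .$$
It solves $\chi_{zz}=\frac z2\chi_z+(\kappa+\frac12)\chi$. For $z\ge0$ we have $\chi>0$, $\chi_z<0$ and $\chi_{zz}>0$. For large $z$ with $|\arg z|\le\pi/3$ we have $\chi=z^{-2\kappa-1}(1+O(z^{-2}))$, and this expansion may be differentiated. By (3),
$$I:=\chi\sigma_z-\chi_z\sigma-\frac z2\chi q\qquad\text{satisfies}\qquad I_z=-p'S\chi_{zz}. \tag{5}$$
Put $J=4|\kappa|\,I\,z^{b\alpha}(\alpha U)^{-b}$. Since $(\alpha U)^b=w^bz^bS$, for large $|\zeta|$ we obtain
$$Jw^b=\zeta K\big(1+O(\zeta^{-1})\big)+O(|P|+|\zeta|^{-1}),\qquad J'=\frac{b\alpha J}{2\zeta}\Big(1-\frac1w\Big)+O(|\zeta|^{-2}|w|^{-b}). \tag{6}$$

Let $\Lambda$ be a large parameter. Later $\alpha$ will be exponentially small in $\Lambda$. Set $\xi=\zeta/\Lambda$ and $J_0=\Lambda\theta^{-\theta}b^{-b}$. Our final unknowns $a,d,j$ are defined by
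$$1+a=\frac{\zeta(w-1)}{J_0w^b},\qquad d=\frac{\zeta D}{J_0w^b},\qquad 1+j=\frac J{J_0}.$$
Let $Q(\xi)$ be the inverse of the decreasing bijection of $(0,\infty)$ given by
$$\varphi(Q)=\frac1Q\Big(\frac{Q+\theta}b\Big)^b .$$
Then $\tilde Q:=\theta(w-1)$ equals $Q(\xi/(1+a))$. With $\rho=a-d$, equations (4) become
$$a'=-(1+\tilde Q)d+\frac{1+a}\zeta+\frac{(1+\tilde Q)(\alpha/w-1)}{2J_0w^b},$$
$$\rho'=\frac{\zeta K}{J_0w^b}-1-\rho-2pd+\frac{1+\rho}{2\zeta}\Big(p-\frac{b\alpha}w\Big).$$
Suppose that $|w|\ge c$, $|j|\le C/\Lambda$ and $|\zeta|$ is large. Then (6) gives
$$\begin{aligned}a'&=-(1+\tilde Q)d+f_1,\\ d'&=a+(2b-\tilde Q)d+f_2,\end{aligned}\qquad\quad |f_i|\le C\Big(\frac{1+|a|+|d|}{|\zeta|}+\frac1\Lambda\Big), \tag{7}$$
$$|j'|\le C\Big(\frac1{\Lambda|\zeta|^2}+\frac{\alpha|1-1/w|}{|\zeta|}\Big). \tag{8}$$
On every path used below, $w$ stays away from zero and the right side of (8) has integral $O(1/\Lambda)$. So the bound on $j$ always propagates, and we will not repeat this point.

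## 4. The slow solution in the complex plane

We have $(\log\varphi)_Q=-\theta(1+Q)/(Q(Q+\theta))$. By the Schwarz–Christoffel formula, $\varphi$ maps the lower half-plane conformally onto the upper half-plane slit along $[0,\xi_f]$, where
$$\xi_f=e^{i\pi\theta}.$$
The bank of the slit facing the positive axis corresponds to $Q\le-1$. Near the tip,
$$1+Q\sim-i\sqrt{(2b/\theta)(\xi/\xi_f-1)}. \tag{9}$$

The linear part of (7) at $a=d=0$ has eigenvalues given by
$$L^2-(2b-Q)L+1+Q=0 .$$
Equivalently, $\omega=L+1$ solves $\omega+2p/\omega=2p-Q$. For $\operatorname{Im}Q<0$, label the roots so that $|L_1+1|<\sqrt{2p}<|L_2+1|$. Then $\operatorname{Im}L_1<0<\operatorname{Im}L_2$. Extend both continuously to real $Q$.

Put $Q_*=2p+\sqrt{8p}$ and $\xi_*=\varphi(Q_*)$. The roots behave as follows:

- On $(0,\xi_*)$, $\ L_2<-1-\sqrt{2p}<L_1<-1$.
- On $(\xi_*,\infty)$, the roots are non-real and conjugate.
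- On the bank of the slit, $L_1\le0<L_2$.
- At $\xi_f$, $\ L_2=2p-1$ and $L_1\sim(1+Q)/(2p-1)$.

With $T=1/Q$ we have
$$|\xi|^{1/\theta}=|T|\,\big|1+\tfrac\theta b(1+T)\big|^{b/\theta}. \tag{10}$$
Since $Q_*>6$, this gives $\xi_*^{1/\theta}\le e^{7/6}/6<1$. Fix a matching radius $r_m$ with $\max(\xi_*,\cos\pi\theta)<r_m<1$, and a large $Z$. Define
$$\Sigma=\{0<|\xi|\le1,\ 0\le\arg\xi\le\pi\theta\},$$
$$\Delta=\{r_m\le|\xi|\le Z,\ \operatorname{Im}\xi\ge0,\ \operatorname{Re}\xi\ge\cos\pi\theta\}.$$
On $\Sigma$ put $\Phi(\xi)=\int_0^\xi L_1$.

**Lemma 2.**

(a) *$\operatorname{Re}L_1<0$ on $\Sigma\setminus\{\xi_f\}$. In particular, both roots have negative real part on $(0,1]$.*

(b) *At any fixed positive distance from $[0,\xi_*]$,*
$$\operatorname{Im}(\xi L_1)\le-c|L_1|\ \text{ on }\Sigma,\qquad \operatorname{Im}L_1\le-c|L_1|\ \text{ on }\Delta,\qquad \operatorname{Im}(\xi L_2)\ge c\ \text{ on }\Sigma\cup\Delta.$$

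(c) *$\operatorname{Im}\Phi(\xi_f)<0$ and $\Phi(\xi_*)<\operatorname{Re}\Phi(\xi_f)<0$.*

*Proof.* (a) Since $L_1\to-1$ at the origin, it suffices to exclude $L_1=-i\sqrt k$ with $0<k\le2p-1<3$. For such a root, put $E=(1-k)^2+4b^2k\le(1+k)^2$. Then
$$|T|^2=\frac{1+k}E\ge\frac1{1+k},\qquad 1+\operatorname{Re}T=1+\frac{(1+2b)k-1}E\ge\frac k{1+k}.$$
By (10) and Bernoulli's inequality, $|\xi|^{1/\theta}\ge|T|(2+\operatorname{Re}T)$. If $k\le1$, the square of the right side is at least $(1+2k)^2/(1+k)^3>1$. If $k\ge1$, it is at least $4/(1+k)>1$. So $\xi\notin\Sigma$.

(b) Away from $\xi_f$, the first two bounds follow from (a), the sign of $\operatorname{Im}L_1$, and compactness. Near $\xi_f$ they follow from (9).

For the third, write $\xi L_2=-\xi Q+\xi(2b-L_1)$. The number $\xi Q=((Q+\theta)/b)^b$ has non-positive imaginary part. Also $\operatorname{Re}(2b-L_1)\ge2p-1-\sqrt{2p}>0$ and $\operatorname{Im}(2b-L_1)\ge0$. So $\operatorname{Im}(\xi L_2)>0$ unless both $\xi$ and $L_1$ are real.

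(c) Integrating along the slit shows that $\Phi(\xi_f)$ is a negative multiple of $e^{i\pi\theta}$. As $\theta<1/2$, its real and imaginary parts are negative.

For the remaining inequality, put $s=\sqrt{2p}$. Go from $\xi_*$ to $0$ and then along the slit to $\xi_f$. On this path $\omega=L_1+1$ increases from $-s$ to $1$, and $T=-\omega/(\omega^2+2p(1-\omega))$. Integration by parts gives
$$\frac{\operatorname{Re}\Phi(\xi_f)-\Phi(\xi_*)}{\xi_*}=1+s-\int_{-s}^1\frac{\operatorname{Re}\xi}{\xi_*}\,d\omega . \tag{11}$$

For $\omega=-sk$ with $0\le k\le1$,
$$TQ_*=\frac{(2+s)k}{1+sk+k^2}\le\frac{4k}{(1+k)^2}.$$
By (10) and concavity, $\xi/\xi_*\le(TQ_*)^\theta\le1+2\theta(\sqrt{TQ_*}-1)$. So the integral over $[-s,0]$ is at most
$$s-2\theta s(\pi-3)\le s-0.49\,\theta.$$

For $0\le\omega\le1$, put $E=\omega^2+2p(1-\omega)\ge2-\omega$. Then
$$|\xi|^{1/\theta}\le\frac\omega Ee^{1-\omega/E}\le\frac\omega Ee^{2-2/E}\le\frac{e\,\omega}2 .$$
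Moreover $\xi_*^{1/\theta}>0.31$. Indeed, for $p$ in $[\frac32,\frac85]$, $[\frac85,\frac74]$ and $[\frac74,2)$, formula (10) with $T\ge\frac18$ gives the respective lower bounds $\frac{17}8/6.8$, $(\frac74)^{3/2}/7.3$ and $(\frac{11}8)^3/8$. Hence $|\xi|/\xi_*\le e^{1.48\theta}\omega^\theta$, and the integral over $[0,1]$ is at most
$$\frac{e^{1.48\theta}\cos\pi\theta}{1+\theta}\le e^{0.48\theta-(\pi^2-1)\theta^2/2}\le1+0.48\,\theta .$$
So (11) is positive. ∎

The function $\Phi$ decreases on $(0,\xi_*)$, and $\operatorname{Re}\Phi$ decreases along the slit. By (c), we can fix $0<\eta_-<\eta_+<\xi_*$ with
$$\Phi(\eta_+)<\operatorname{Re}\Phi(\xi_f)<\Phi(\eta_-)<\operatorname{Re}\Phi(r_m\xi_f). \tag{12}$$
From now on
$$\alpha=e^{-\Lambda\eta/b},\qquad \eta\in[\eta_-,\eta_+].$$

## 5. The inner solution on the real line

Let $Y^{\rm in}$ solve (3) with $U=0$, $G=\lambda^{1/b}$, $G_z=0$, $\sigma=1$ at $z=0$, where $\lambda>0$.

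**Lemma 3.** *For every sufficiently large $z_0$ there are $0<\lambda_-<\lambda_+$ with the following properties. For $\lambda\in[\lambda_-,\lambda_+]$ and small $\alpha>0$, $Y^{\rm in}$ exists on $[0,z_0]$ with $G>0$. At $z_0$, uniformly in $\lambda$ as $\alpha\to0$,*
$$U\asymp1,\qquad -\sigma_z\asymp1,\qquad P\to\infty,\qquad w/P\to1 .$$
*Moreover, $I(z_0)\ge c$ for $\lambda=\lambda_-$, and $I(z_0)\le-c$ for $\lambda=\lambda_+$.*

*Proof.* In terms of $S$, system (3) reads
$$S_z=b\Big(2\sigma_z-\frac z2S+\frac{\mathcal N}2\Big),\qquad \sigma_z=\frac z2q-\Big(\kappa+\frac12\Big)\int_0^zq,\qquad \mathcal N=\alpha UG^{-\theta}. \tag{13}$$

*Step 1: $\alpha=0$.* The system is then linear, so $S=S^0+\lambda S^1$, with $S^1(0)=1$ and $S^0=-b^2z^2/2+O(z^4)$. Let $m=-S^0/S^1$. Let $(0,z^*)$ be the maximal interval on which $S^1>0$ and $m_z>0$.

For $z_1<z^*$ and $\lambda=m(z_1)$, the first zero of $S$ is $z_1$, and it is simple. By (5), the value of $I$ there is
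$$\mathcal I(z_1)=|\chi_z(0)|-p'\int_0^{z_1}\big(m(z_1)-m\big)S^1\chi_{zz}\,dz .$$
This function is strictly decreasing, and positive for small $z_1$. We claim that it changes sign.

Suppose not. Then $m$ is bounded. By monotone convergence, the solution with $\lambda=\sup m$ has $S>0$ and $I\ge0$ on $[0,z^*)$.

If $z^*<\infty$, the bounded meromorphic function $m$ is analytic at $z^*$, and $S=S_z=0$ there. So at $z^*$ we have $\sigma_z=0$ and
$$0\le S_{zz}=-b^2\sigma,\qquad 0\le I=(\tfrac z2\chi-\chi_z)\sigma.$$
Thus $\sigma(z^*)=0$ and the solution vanishes identically, which is false.

If $z^*=\infty$, then $\int S\chi_{zz}<\infty$, so $\int_0^zS$ grows at most polynomially. The inequality $I\ge0$ forces $\sigma_z>0$ at any zero of $\sigma$, so $\sigma>0$. The bounds $0\le I\le I(0)$ give
$$0\le\sigma'+(1+o(1))\sigma-p'S\le o(1)\qquad(\zeta\to\infty).$$
The function $\Psi=2b\sigma-S$ satisfies $\Psi'=bS>0$. There are two cases.

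- If $\Psi\le0$ throughout, then $\sigma'\ge(2p-1-o(1))\sigma$, and $S\ge2b\sigma$ grows exponentially.
- Otherwise $\Psi\ge c$ eventually. Then $W=p'\Psi/b-\sigma$ satisfies $W'\ge\sigma/2\ge\Psi/(4b)\ge c\max(1,W)$, so $\Psi$ grows exponentially.

Both contradict polynomial growth. This proves the claim.

For $\lambda=m(z_1)$, let $\bar S$ equal $S$ on $[0,z_1]$ and $0$ afterwards. Define $\bar\sigma$ from $\bar S$ by the second equation in (13). For $z\ge z_1$, the corresponding $I$ is the constant $\mathcal I(z_1)$.

When this constant is zero, $\bar\sigma_z=-(z/2-\chi_z/\chi)\bar\sigma$ for $z\geq z_1$. Since $\bar\sigma_z(z_1)=S_z(z_1)/(2b)<0$, it follows that $\bar\sigma_z<0$ on $[z_1,\infty)$. Given $z_0>z_1+2$, choose $\lambda_\pm$ on either side of this value of $\lambda$, so close to it that $\bar\sigma_z\le-c$ on $[z_1,z_0]$ for all $\lambda\in[\lambda_-,\lambda_+]$.

*Step 2: $\alpha\to0$.* On $[0,z_1-\epsilon]$ the solution converges by regular perturbation. Afterwards $G$ cannot reach zero, since $G_z$ would tend to $\alpha U/2>0$.

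The Volterra equation in (13) controls $\sigma$ in $C^1$ by $S$ in $C^0$. So $\sigma_z\le-c/2$ as long as $S\le2\bar S(z_1-\epsilon)$. At that level (13) gives $S_z<0$ for small $\alpha$, so the level is never reached. Therefore $S\to\bar S$ uniformly and $\sigma\to\bar\sigma$ in $C^1[0,z_0]$.

This proves every assertion except $w/P=\mathcal N/(-4\sigma_z)\to1$. By the mean value theorem, $S_z\to0$ at some point of $[z_0-1,z_0]$. At that point $\mathcal N+4\sigma_z\to0$. On the same interval,
$$(\log\mathcal N)_z=\frac\theta{2S}(-4\sigma_z-\mathcal N)+O(1),\qquad S\to0 .$$
So from that point on, $\mathcal N/(-4\bar\sigma_z)$ cannot leave any fixed neighbourhood of $1$. ∎

Let $j_0(\lambda,\eta,\Lambda)$ be the value of $j$ for $Y^{\rm in}$ at $z_0$. By Lemma 3 and the definition of $J$, for large $\Lambda$,
$$j_0>1\ \text{ at }\lambda_-,\qquad j_0<-1\ \text{ at }\lambda_+. \tag{14}$$
Call $(\lambda,\eta,\Lambda)$ *admissible* if $|j_0|\le1/\Lambda$. All estimates below are uniform over admissible parameters with $\Lambda$ large.

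**Lemma 4.** *Let $z_0$ and $C_1$ be large. For admissible parameters there is a first point $\hat\zeta>z_0^2/4$ at which $\zeta\rho=C_1$. It depends continuously on the parameters, and $\hat\eta:=\hat\zeta/\Lambda=\eta+o(1)$. At $\hat\zeta$,*
$$|a|+|d|\le CC_1/\Lambda,\qquad a+L_1d\ge cC_1/\Lambda,$$
*with $c,C$ independent of $C_1$.*

*Proof.* We have $1+\rho=-z^{p}\sigma_z/(J_0(\alpha U)^b)$. So at $z_0$, Lemma 3 gives $\log\rho=\Lambda\eta+O(\log\Lambda)$ and $s:=d/a\to0$.

Fix $\bar\eta\in(\eta_+,\xi_*)$ and put $s_*=1/(1+\sqrt{2p})$. While $\xi\le\bar\eta$, $a>0$ and $|s|\le s_*$, we have $\tilde Q\ge Q(\bar\eta)>Q_*$. Equation (7) then gives
$$s'=1+2bs+s^2-\tilde Qs(1-s)+O\Big(\frac1\zeta+\frac1{\zeta\rho}\Big),$$
$$(\log\rho)'=-1-\frac{2ps}{1-s}+O\Big(\frac1\zeta+\frac1{\zeta\rho}\Big).$$
The errors are small while $\zeta\rho\ge C_1$.

At $s=s_*$, the main part of $s'$ equals $-(\tilde Q-Q_*)s_*(1-s_*)\le-c$. At $s=-\epsilon$, with $0<\epsilon\le1/20$, it exceeds $1/2$. So $-\epsilon\le s\le s_*$ persists, and $(\log\zeta\rho)'\le-1/2$.

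While $a$ exceeds a constant $A(\epsilon)$, $\tilde Q$ is so large that $s\le\epsilon$ persists as well. During this stage $(\log\rho)'=-1+O(\epsilon+1/\zeta)$, so the stage ends at $\zeta=\Lambda(\eta+O(\epsilon))$. After a further length $O(\log\Lambda)$, $\zeta\rho$ crosses $C_1$ transversally. Since $\epsilon$ is arbitrary, $\hat\eta=\eta+o(1)$.

Finally, $1+L_1s\ge c$, because $|L_1|<1/s_*$ on $(0,\bar\eta]$. ∎

We fix $z_0$ so large that also the first term of (8), on the real half-line $\zeta\ge z_0^2/4$, has integral at most $1/(4\Lambda)$.

## 6. Continuation into the complex plane

### 6.1 Three tools

**Stable segments.** Consider a segment of unit direction $\omega$, away from $\xi=0$ and $\xi=\xi_f$, on which $\operatorname{Re}(\omega L_k)\le-c$ for $k=1,2$. *If $|a|+|d|=O(1/\Lambda)$ at its start, the same holds along it.*

To see this, note that the linear part of (7) along the segment ranges over a compact set of stable matrices $M$ and varies at rate $O(1/\Lambda)$. Solve $\mathsf PM+M^*\mathsf P=-{\rm Id}$. For small $V=(a,d)$, the derivative of $V^*\mathsf PV$ is at most $-\frac12|V|^2+C|V|/\Lambda$, which proves the claim.

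**Diagonal form.** On $\Sigma\cup\Delta$, away from $0$ and $\xi_*$, put
$$v_k=a+L_kd,\qquad |v|=\max_k|v_k|\asymp|a|+|d|,\qquad g=|\xi-\xi_f|^{1/2}\asymp|L_1| .$$
Since $|dQ/d\xi|+|dL_k/d\xi|\le C/g$, system (7) gives
$$v_k'=L_kv_k+O\big(|v|^2/g+1/\Lambda\big)\qquad\text{when }|v|\le cg^2. \tag{15}$$
For a real solution, $v_2=\bar v_1$ on $(\xi_*,\infty)$.

**Stopping points.** Let $\varepsilon>0$ be small. It is chosen after all other constants and before $\Lambda$; the constants $c,C$ do not depend on it. Put
$$r_{\rm out}=1-(\varepsilon^2\Lambda)^{-2/3}.$$
Consider a family of arcs $\{re^{i\vartheta}:\vartheta_0\le\vartheta\le\pi\theta\}$, with $r\le r_{\rm out}$, at a fixed positive distance from $[0,\xi_*]$. Suppose a solution has $|v|\le C/\Lambda$ at their initial points.

Continue the solution counterclockwise along each arc until $|v|$ first equals $h:=\varepsilon(1-r)$. If this happens before the slit, call that point the *stopping point* $\xi(r)$, and put
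$$\Theta(r)=\log v_1(\xi(r))-\Lambda\Phi(\xi(r)).$$

**Lemma 5.** *At a stopping point, $|v_1|=h$ and the crossing is transversal. So the stopping point persists, smoothly in $r$ and continuously in the data, until it meets the slit. Moreover,*
$$\frac1\Lambda\Big|\frac{d\Theta}{dr}\Big|+\Big|\frac d{dr}\operatorname{Re}\Phi(\xi(r))\Big|\le C\varepsilon\,|L_1(\xi(r))| .$$

*Proof.* On the arc, $g^2\ge1-r$ and $1/\Lambda\le\varepsilon hg$. While $|v|\le h$, (15) therefore gives $v_k'=L_k(v_k+O(\varepsilon h))$.

By Lemma 2(b), the second mode is damped along the arc, so $|v_2|\le C\varepsilon h$. Where $|v_1|\ge h/2$, we have $(\log v_1)'=L_1(1+O(\varepsilon))$. By Lemma 2(b) again, $\log|v_1|$ increases there at rate at least $cg$ per unit length in $\zeta$. This proves transversality.

Along the curve of stopping points,
$$\frac d{dr}\log v_1=\Lambda L_1(1+O(\varepsilon))\Big(\frac\xi r+i\xi\frac{d\vartheta}{dr}\Big).$$
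The real part of the left side is $-1/(1-r)=O(\varepsilon^2\Lambda g)$. Since $\operatorname{Re}(i\xi L_1)\ge cg$, this forces $|d\vartheta/dr|\le C$. Both estimates follow. ∎

### 6.2 The inner solution

**Proposition 6.** *For admissible parameters, $Y^{\rm in}$ exists on the real line up to $\xi=r_m$, where $|v|\le C/\Lambda$. It has a stopping point on the circle $|\xi|=r_m$. For a branch of the logarithm that is continuous in the parameters,*
$$\Theta^{\rm in}(r_m)=-\Lambda\big(\Phi(\eta)+O(\varepsilon)\big).$$

*Proof.* Near $\xi=\hat\eta$, the variable $j$ varies by $O(\Lambda^{-2})$, and the $\Lambda f_i$ are bounded holomorphic functions of $(\xi,a,d,\Lambda j)$. Hence
$$v_k'=L_kv_k+F_k(\xi)/\Lambda+O(|v|^2+\Lambda^{-2}),$$
where the $F_k$ are holomorphic, real on the real line, and bounded independently of $C_1$. So $\tilde v_k=v_k+F_k/(\Lambda L_k)$ satisfies
$$\tilde v_k'=L_k\tilde v_k+O(|\tilde v|^2+\Lambda^{-2}). \tag{16}$$
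By Lemma 4, we can fix $C_1$ so that $\tilde v_1\ge1/\Lambda$ and $|\tilde v|\le C/\Lambda$ at $\hat\zeta$.

For small $\beta$, let $\Omega$ be the set of $\xi$ near $\hat\eta$ with
$$\Phi(\xi)=\Phi(\hat\eta)-\ell e^{i\gamma},\qquad 0\le\ell\le\beta,\quad 0\le\gamma\le\pi/2 .$$
On $\Omega$ we have $-\pi/2<\arg(L_2/L_1)\le0$. So neither linear mode grows along the curves $\gamma={\rm const}$. Variation of constants in (16) gives $|\tilde v|\le C/\Lambda$ on $\Omega$, and
$$\big|\tilde v_1-\tilde v_1(\hat\zeta)\,e^{\Lambda(\Phi-\Phi(\hat\eta))}\big|\le C\beta/\Lambda\le1/(2\Lambda). \tag{17}$$

By Lemma 2(b), $\operatorname{Re}\Phi$ strictly increases counterclockwise along circles. Take $r_{\rm in}=\hat\eta+\beta_1$, with $\beta_1>0$ small and fixed. The circle of radius $r_{\rm in}$ then runs inside $\Omega$ from the real line to a point $\xi_0$ on the side $\gamma=\pi/2$, and $\arg\xi_0\ge c$.

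At $\xi_0$ the exponential in (17) has modulus one. So $|\tilde v_1|\ge1/(2\Lambda)$ and $|\tilde v_2|\le C|\tilde v_1|$ there. By (16) and Lemma 2(b), both inequalities persist further along the circle while $|v|\le h$. Moreover $\log\tilde v_1$ has bounded derivative there, with real part at least $c$. A stopping point therefore occurs within $\zeta$-length $O(\log\Lambda)$. Together with (17), this gives a continuous branch
$$\Theta^{\rm in}(r_{\rm in})=-\Lambda\Phi(\hat\eta)+O(\log\Lambda).$$

By Lemma 2(a), if $\vartheta_0>0$ is small, the segments from $\hat\eta$ to the points with $r_{\rm in}\le|\xi|\le r_m$ and $0\le\arg\xi\le\vartheta_0$ are stable. So $|a|+|d|\le C/\Lambda$ at those points, and Lemma 5 applies for $r_{\rm in}\le r\le r_m$.

It gives $\operatorname{Re}\Phi(\xi(r))=\Phi(\eta)+O(\varepsilon)$. By (12), this is smaller than $\operatorname{Re}\Phi(r\xi_f)$, so the stopping point never meets the slit. Integrating the bound on $d\Theta/dr$ finishes the proof. ∎

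### 6.3 The outer solution

Let $Y^{\rm out}$ be the solution from Lemma 1 with $\delta=0$ and $\Xi_0=J_0\alpha^b/(2|\kappa|)$.

**Proposition 7.** *$Y^{\rm out}$ exists for real $\xi\ge r_m$, with $|a|+|d|\le C/\Lambda$. It has a stopping point on the circle $|\xi|=r_m$. For a branch of the logarithm that is continuous in the parameters,*
$$\Theta^{\rm out}(r_m)=-\Lambda\big(\Phi(\xi_f)+O(\varepsilon)\big).$$

*Proof. Step 1: large $\xi$.* On the line $x=1$ we have $\zeta=1/(4t)$, $\zeta P=-\tau/S$ and $\zeta(w-1)=U_t/(2G)$. So Lemma 1 and (6) give, as $\zeta\to\infty$,
$$j\to0,\qquad \rho\to2|\kappa|p'/J_0,\qquad d\to(\alpha-1)/(2J_0).$$
For large $|\xi|$, the roots are close to $b\pm i\sqrt{1-b^2}$, whose arguments lie in $(-\pi/3,\pi/3)$. So the half-line from $\infty$ to $10Z$ is stable. The segments from $10Z$ to the arc $\Delta\cap\{|\xi|=Z\}$ are stable too. Hence $|v|\le C/\Lambda$ on all of them.

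*Step 2: the region $\Delta$.* Let $R_0$ be large. For $\cos\pi\theta+R_0\Lambda^{-2/3}\le\ell\le Z$, put $\Delta_\ell=\Delta\cap\{\operatorname{Re}\xi\ge\ell\}$. Suppose the solution is holomorphic on $\Delta_\ell$ with $|v|\le cg^2$, and let $M=\sup_{\Delta_\ell}\Lambda g|v|$. Since $\Lambda g^3\ge R_0^{3/2}$, the error in (15) is at most
$$E=C(1+R_0^{-3/2}M^2)/\Lambda .$$

Every point of $\Delta_\ell$ is reached from the outer circle by a downward vertical segment in $\Delta_\ell$. On it, with $s$ the arc length in $\zeta$, Lemma 2(b) gives
$$\frac{d|v_1|}{ds}\le-cg|v_1|+E,\qquad \Big|\frac{d\log g}{ds}\Big|\le CR_0^{-3/2}g .$$
Hence $g|v_1|\le CE$.

On the real line, $|v_2|=|v_1|\le CE$. Every point of $\Delta_\ell$ is reached from the real line by a counterclockwise arc in $\Delta_\ell$, along which $v_2$ is damped. So $|v_2|\le CE$ throughout.

Thus $M\le C(1+R_0^{-3/2}M^2)$. Fix $R_0$ large and decrease $\ell$ continuously from $Z$. By continuity, the solution extends holomorphically, with
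$$|v_1|\le\frac C{\Lambda g},\quad |v_2|\le\frac C\Lambda\qquad\text{on }\Delta\cap\{\operatorname{Re}(\xi-\xi_f)\ge R_0\Lambda^{-2/3}\}. \tag{18}$$
This set contains $[r_m,Z]$.

*Step 3: the turning point.* Keep $\varepsilon$ fixed and let $\Lambda\to\infty$. Rescale by
$$\xi=\xi_f(1+\Lambda^{-2/3}X),\qquad a=\Lambda^{-2/3}\hat a,\qquad 1+\tilde Q=\Lambda^{-1/3}\hat Q .$$
The set in (18) becomes the half-plane $\operatorname{Re}(\xi_fX)\ge R_0$. The arc of radius $r_{\rm out}$ becomes the half-line $\operatorname{Re}X=-R$, $\operatorname{Im}X\le0$, where $R=\varepsilon^{-4/3}$. On the part of this arc covered by (18), we have $|v|\le C\varepsilon h<h$.

On the half-plane, and along the arc as long as $|v|\le h$, the functions $\hat a,\hat Q$ are locally bounded and $v_2=O_\varepsilon(1/\Lambda)$. Hence
$$\Lambda^{2/3}d=-\frac{\hat a}{2p-1}+o(1),\qquad \Lambda^{2/3}v_1=\hat a+o(1).$$
By (4), $\tilde Q'=-w\tilde Qd/(1+a)+O(1/\Lambda)$, and here $w\to-b/\theta$. Also $\tilde Q=Q(\xi/(1+a))$, to which (9) applies. So subsequential limits exist, and every limit satisfies
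$$\hat Q^2=\frac{2b}\theta(\hat a-X),\qquad \hat Q_X=\gamma\Big(\hat Q^2+\frac{2b}\theta X\Big),\qquad \gamma=\frac{\xi_f}{2(2p-1)} .$$

Write $\hat Q=-\psi_X/(\gamma\psi)$. Then $\psi_{XX}=k^3X\psi$, where
$$k^3=-2b\gamma^2/\theta,\qquad \arg k=(2\theta-1)\pi/3\in(-\pi/3,0).$$
By (9) and (18), $\psi_X/\psi\sim-k^{3/2}X^{1/2}$ as $X\to+\infty$. So $\psi$ decays, and is a multiple of the Airy function ${\rm Ai}(kX)$. The limit is therefore unique:
$$k\hat a=kX-\big({\rm Ai}'(kX)/{\rm Ai}(kX)\big)^2 .$$

The half-line $\operatorname{Re}X=-R$ crosses the ray $kX<0$ at a point with $\operatorname{Im}X<0$, that is, before the slit. The Airy function is real on that ray. So at the crossing, either $\hat a$ has a pole or $|\hat a|\ge|X|\ge R$. The rescaled stopping level is only $\varepsilon R$. Hence a stopping point exists on the circle of radius $r_{\rm out}$.

By the uniform transversality in Lemma 5, its rescaled position converges, and $\Lambda^{2/3}v_1$ there converges to a non-zero constant. This gives a continuous branch
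$$\Theta^{\rm out}(r_{\rm out})=-\Lambda\Phi(\xi_f)+O(\log\Lambda).$$

*Step 4: back to $r_m$.* Apply Lemma 5 with $\vartheta_0=0$, decreasing $r$ from $r_{\rm out}$ to $r_m$. The gap $\operatorname{Re}\Phi(r\xi_f)-\operatorname{Re}\Phi(\xi(r))$ is positive until the stopping point meets the slit.

As $r$ decreases, the first term increases at rate $\cos(\pi\theta)|L_1(r\xi_f)|$. The second changes at rate at most $C\varepsilon|L_1(\xi(r))|$. So the gap increases whenever $\xi(r)$ is near the slit, and it cannot vanish. Integrating the bound on $d\Theta/dr$ finishes the proof. ∎

## 7. Matching and proof of Theorem 1

Let $z_m=2\sqrt{\Lambda r_m}$ be the point corresponding to $\xi=r_m$.

**Lemma 8.** *Consider two real solutions of (3) with the same $\alpha$. Suppose that at $z_m$ both have $G>0$ and $|v|+|j|\le C/\Lambda$, and that their values of $j$ agree. Suppose both have stopping points on $|\xi|=r_m$, with values of $\Theta$ that agree modulo $2\pi i$. Then the solutions agree up to scaling.*

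*Proof.* At both stopping points $|v_1|=h$, so $\operatorname{Re}\Phi$ takes the same value there. It is strictly increasing along the arc, so the two points coincide. Hence the two values of $v_1$ coincide as well.

Let brackets denote differences between the two solutions. Cauchy estimates for the error terms in (7) and (8) give, along the arc,
$$[v_k]'=L_k[v_k]+O\big(\varepsilon|[v]|+|[j]|\big),\qquad [j]'=O\big((|[v]|+|[j]|)/\Lambda\big).$$
At the real starting point, $[v_2]=\overline{[v_1]}$ and $[j]=0$. So there
$$|[v_1]|\ge\max\big(|[v_2]|,\,|[j]|/\varepsilon\big).$$
By Lemma 2(b), the first mode grows along the arc at a fixed rate and the second decays. So this inequality persists. At the stopping point $[v_1]=0$, hence $[v]=[j]=0$. Uniqueness for the ODE finishes the proof. ∎

*Proof of Theorem 1.* Take a large integer $k$ and put $\Lambda_0=\pi k/|\operatorname{Im}\Phi(\xi_f)|$. Let
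$$\mathcal B=[\lambda_-,\lambda_+]\times[\eta_-,\eta_+]\times[\Lambda_0,3\Lambda_0].$$
For large $k$, all previous estimates apply and $\alpha<\alpha_0$ on $\mathcal B$. Let $\mathcal A\subset\mathcal B$ be the compact set of admissible parameters.

For small $\delta>0$, let $Y^{\rm in}_\delta$ solve (2) with the initial data of $Y^{\rm in}$. Let $Y^{\rm out}_\delta$ be given by Lemma 1 with the same $\Xi_0$ as $Y^{\rm out}$. By continuous dependence, for parameters in $\mathcal A$ these solutions exist with $G>0$ on $[0,z_m]$ and $[z_m,\infty)$ respectively. Their values at $z_m$ converge uniformly on $\mathcal A$ as $\delta\to0$.

Use these two values as initial data for the *limit* system (3) at $z_m$. Let $j_\delta^{\rm in},j_\delta^{\rm out}$ be the resulting values of $j$ at $z_m$. By transversality, the stopping points on $|\xi|=r_m$ persist. They define continuous functions $\Theta_\delta^{\rm in},\Theta_\delta^{\rm out}$ on $\mathcal A$. Propositions 6 and 7, estimate (8) and the choice of $z_0$ give, for small $\delta$,
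$$\Theta_\delta^{\rm out}-\Theta_\delta^{\rm in}=\Lambda\big(\Phi(\eta)-\Phi(\xi_f)+E_1\big),\qquad j_\delta^{\rm in}-j_\delta^{\rm out}=j_0+E_2/\Lambda,$$
with $|E_1|\le C\varepsilon$ and $|E_2|\le1$. By Tietze's theorem, extend $E_1,E_2$ continuously to $\mathcal B$ with the same bounds.

Consider the three real functions
$$j_0+\frac{E_2}\Lambda,\qquad \Phi(\eta)-\operatorname{Re}\Phi(\xi_f)+\operatorname{Re}E_1,\qquad \Lambda\big(|\operatorname{Im}\Phi(\xi_f)|+\operatorname{Im}E_1\big)-2\pi k .$$
For small $\varepsilon$, each has opposite signs on one pair of faces of $\mathcal B$:

- the first on $\lambda=\lambda_\pm$, by (14);
- the second on $\eta=\eta_\pm$, by (12);
- the third on $\Lambda=\Lambda_0$ and $\Lambda=3\Lambda_0$.

By the Poincaré–Miranda theorem they have a common zero. At that zero $|j_0|\le1/\Lambda$, so it lies in $\mathcal A$. Lemma 8 shows that $Y_\delta^{\rm in}(z_m)$ and $Y_\delta^{\rm out}(z_m)$ agree up to scaling. Scaling is a symmetry of (2), so the two pieces join to a single solution. We extend it to $z<0$ by parity.

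This works for every small $\delta>0$, hence for $\delta=1/(n-1)$ with every large $n$. By Lemma 1, the resulting pair $(u,\Pi)$ solves (1) in $\mathbb R^n\setminus\{0\}$, with $\nabla u$ and $\Pi$ locally Lipschitz there.

Since $G>0$, including on the axis, $\mathcal Du$ never vanishes. The differentiated system is therefore locally uniformly elliptic, and Schauder theory for Stokes-type systems [9] gives smoothness away from $0$. Homogeneity gives $|\mathcal Du|\asymp|\mathbf x|^{\alpha-1}$.

Finally, $\nabla u=O(|\mathbf x|^{\alpha-1})$, while the stress and pressure are $O(|\mathbf x|^{2\kappa})$ with $2\kappa>-1$. They have the stated integrability, and the boundary terms on small spheres tend to zero. So (1) holds weakly across the origin. ∎

## 8. Proof of Theorem 2

Let $(u_0,\Pi_0)$ be the solution from Theorem 1, and now write $r=|\mathbf x|$. Identify $\mathbb R^n\setminus\{0\}$ with the cylinder $\mathbb R\times S^{n-1}$ through $\log r$. Put $H^m_\gamma=r^\gamma H^m(\mathbb R\times S^{n-1})$, with $m>n$. We seek
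$$u=u_0+r^\alpha v,\qquad \Pi=\Pi_0+r^{2\kappa}\varpi.$$
The linearized operator is
$$\mathcal L(v,\varpi)=\Big(r^{1-2\kappa}\big[\operatorname{div}\big(\mathbb S_0'(\mathcal Du_0)\mathcal D(r^\alpha v)\big)-\nabla(r^{2\kappa}\varpi)\big],\ \ r^{1-\alpha}\operatorname{div}(r^\alpha v)\Big).$$
It has smooth translation-invariant coefficients on the cylinder. It is elliptic in the sense of Douglis–Nirenberg, because $\mathbb S_0'(\mathcal Du_0)$ is positive definite on symmetric matrices.

A translation-invariant elliptic system on a cylinder with closed cross-section is an isomorphism between the corresponding weighted Sobolev spaces, for all weights outside a discrete set [12, §§1–2]. So we can choose $0<\gamma<\min(2-2\alpha,\,2\alpha-2\kappa)$ such that
$$\mathcal L:H^{m+2}_\gamma\times H^{m+1}_\gamma\to H^m_\gamma\times H^{m+1}_\gamma$$
is invertible.

Let $\phi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\iota\in\{0,1\}$. We solve
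$$\mathcal L(v,\varpi)=\big(-\phi(r/r_0)\,r^{1-2\kappa}\mathcal F,\ 0\big),$$
where
$$\mathcal F=\operatorname{div}\big[\mathbb S_\mu(\mathcal Du)-\mathbb S_0(\mathcal Du_0)-\mathbb S_0'(\mathcal Du_0)\mathcal D(u-u_0)\big]-\iota\,(u\cdot\nabla)u .$$
On the unit ball of the weighted space, the unweighted norm of $v$ on $\{r\le2r_0\}$ is $O(r_0^\gamma)$. The right side has three parts:

- a remainder quadratic in $v$;
- a term carrying the factor $\mu r^{2-2\alpha}$;
- a term carrying the factor $\iota r^{2\alpha-2\kappa}$.

Since $H^m$ is an algebra, the norm and the Lipschitz constant of the right side tend to zero with $r_0$. The contraction principle gives a solution in $B_{r_0}\setminus\{0\}$ with
$$u=u_0+O(r^{\alpha+\gamma}),\qquad \nabla u=\nabla u_0+O(r^{\alpha-1+\gamma}).$$
As before, it is smooth away from $0$ and is a weak solution in $B_{r_0}$. This proves the local assertions.

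Now let $\mu>0$ and $\iota=0$. Multiply $u$ and $\Pi$ by a cutoff supported in $B_{r_0}$ and equal to $1$ near the origin. Restore zero divergence with a Bogovskiĭ correction, smooth and supported in an annulus. Since $\mathbb S_\mu$ is smooth, the new pair solves (1) with a force $f\in C_c^\infty(\mathbb R^n)$, and its singularity at the origin is unchanged. ∎
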